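\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ad}{\mathbf A}
\newcommand{\af}{\mathbf A_f}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
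\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\nrd}{\operatorname{nrd}}

\begin{document}

\title[Toric periods in large weight]
{Non-vanishing of toric periods of eigenforms of large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an imaginary quadratic field and $f$ a newform of weight $k$, bounded
level and trivial character, without complex multiplication by $E$. Consider the
anticyclotomic Hecke characters $\chi$ of bounded conductor and infinity type
$(z/\bar z)^j$, $|j|<k/2$, for which the root number of $f\times\chi$ is $+1$.
We show that $L(\frac12,f,\chi)$ vanishes for only $o(k)$ of them. This holds for
each individual $f$, and uniformly over intervals of values of $j$. In particular
the first non-vanishing twist is bounded independently of the weight. The proof
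combines the mod $p$ representation theory of $GL_2(\QQ_p)$, at two different
primes, with the theorems of Szemer\'edi and Ratner.
\end{abstract}

\maketitle

\section*{Introduction}

In his lecture at the Warsaw congress \cite{Mz}, Mazur predicted that the
anticyclotomic twists of a modular $L$-function should almost never vanish at the
center to a higher order than the functional equation requires. He let the
conductor of the twist run through the powers of a prime, and in this form the
conjecture was proved by Vatsal \cite{V} and Cornut \cite{Cor}. One can instead
fix the conductor and let the infinity type $(z/\bar z)^j$ vary, as Greenberg did
for forms with complex multiplication \cite{G}. For a form of weight $k$ the
question then divides in two. If $|j|\geq k/2$, the central values are given by
derivatives of the form at CM points, and they are interpolated by bounded
$p$-adic measures \cite{H}. If $|j|<k/2$, they are given by toric periods on a
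definite quaternion algebra, and no bounded interpolation is known unless the form
is ordinary. This second range is finite, so an asymptotic statement about it has
to allow the form to change. The usual minimalist expectation is that, as $k$
grows, almost all central values with root number $+1$ are non-zero. The theorems
of Chida and Hsieh in this range \cite{CH} keep the form and the infinity type
fixed, and so do the results of \cite{MV} and \cite{BT} on varying quadratic
fields. As far as I know, even a positive proportion of non-vanishing in $j$ was
not known for an individual form.

This paper proves the expectation, and does so for every form separately. Fix an
imaginary quadratic field $E$, an integer $N$ and $\epsilon>0$. Theorem
\ref{mainthm} provides a length $l$ with the following property. Let $f$ be any
newform of level dividing $N$, trivial character and weight $k$, without complex
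multiplication by $E$, and let $I\subset(-k/2,k/2)$ be any interval of at least
$l$ integers. Then at most $\epsilon|I|$ anticyclotomic characters of conductor
dividing $N$, with $j\in I$ and root number $+1$, have vanishing central value.
Since $l$ does not depend on $k$, a single finite set of characters supplies
non-vanishing twists for the forms of all large weights, whenever the root number
permits.

The limits of the result should be stated. The exceptional set is shown to have
density zero, and I do not know whether its cardinality is bounded. The length $l$
is not made effective. Nothing is proved about derivatives when the root number is
$-1$.

There are two steps, and each uses its own prime. At a prime $p$ inert in $E$, we
show that the periods of an eigenform, as functions of $j$, satisfy linear
recurrences of bounded order with $p$-adic analytic coefficients. This rests on
the finiteness theorems of Colmez \cite{Co} and Pa\v sk\=unas \cite{P,PT} and on
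the distribution algebras of Schneider and Teitelbaum \cite{ST}. The idea of
obtaining bounds uniform in the weight from a single module over an Iwasawa
algebra comes from work of Marshall \cite{Ma} and Fu \cite{F} on multiplicities.
Szemer\'edi's theorem then shows that a positive density of zeros forces vanishing
on a complete arithmetic progression. This is a uniform version of an argument of
B\'ezivin \cite{Be} and Methfessel \cite{Me}; see also \cite{BGT}.

Vanishing on a progression is a linear relation among the values of the eigenform
at finitely many points. We reduce this relation modulo a second prime, split in
$E$ and chosen after the progression is known, and refute it with Ratner's
theorem. This use of unipotent flows is due to Vatsal and Cornut. They dispose of
far translates of one fixed form. We have instead infinitely many forms, and a
relation that survives only translation by a compact group. Proposition
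\ref{branch} recovers the far translates from the reductions of these forms.

The first two sections contain the general results, which make no reference to
$E$. They are applied to toric periods in \S3, and \S4 records two consequences.

\section{Branches of mod $p$ representations and a global consequence}

Let $p\geq5$ be a prime and $\FF$ a finite field of characteristic $p$. Put
$G=PGL_2(\QQ_p)$, $K=PGL_2(\ZZ_p)$ and $\fg=\mathfrak{sl}_2(\ZZ_p)$. The principal
congruence subgroups of $K$ are $K_r=\exp(p^r\fg)$, $r\geq1$. We write
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
t=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad X=n(1)-1.$$
Let $o$ be the vertex of the Bruhat--Tits tree fixed by $K$. A {\it ball} is a
subset $B=h\ZZ_p$ of $\PP^1(\QQ_p)$, with $h\in G$. Its {\it branch} is the set of
vertices $\cT_B=\{hn(b)t^io \mid b\in\ZZ_p,\ i\geq0\}$. For $\nu\geq1$ the balls
$\kappa t^\nu\ZZ_p$, $\kappa\in K$, are said to have {\it level} $\nu$. Their
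branches partition the set of vertices at distance at least $\nu$ from $o$.

Let $\Sigma$ be a smooth admissible $\FF[G]$-module of finite length.

\begin{thm}\label{colmez}
(Colmez, \cite[\S\S III.3, IV.2]{Co}; for (b) see also \cite[\S4]{E2}.)
There is a finite $K$-stable subspace $W\subset\Sigma$ with the following
properties. Put $W_{go}=gW$ and $\Sigma_B=\sum_{x\in\cT_B}W_x$.
\begin{itemize}
\item[(a)] $\Sigma$ is the quotient of $\bigoplus_xW_x$ obtained by identifying
the two copies of $W_x\cap W_y$ for each pair of adjacent vertices $x,y$.
\item[(b)] The kernel of $X$ on $\Sigma_{\ZZ_p}$ is finite.
\end{itemize}
\end{thm}

Let $M=\Sigma^\vee$ be the compact dual, and let $M_B\subset M$ consist of the
linear forms that vanish on $W_x$ for all $x\notin\cT_B$. Thus $gM_B=M_{gB}$.
By (a), a linear form that vanishes on $W_x$ whenever $d(x,o)<\nu$ can be cut into
its restrictions to the branches of level $\nu$. These forms therefore make up the
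direct sum of the $M_B$ with $B$ of level $\nu$, which is open in $M$. For the same
reason, restriction identifies $\cL=M_{\ZZ_p}$ with an open submodule of
$\Sigma_{\ZZ_p}^\vee$. By (b), $\cL$ is finitely generated over $\FF[[X]]$.

\begin{lem}\label{deep}
There is a $c\geq1$ such that $(g-1)\cL\subset X^{p^r}\cL$ for all $r\geq0$ and
$g\in K_{r+c}$.
\end{lem}

\begin{proof}
Let $\cL_r=\bigoplus_{b\bmod p^r}n(b)t^r\cL$. It consists of the elements of $\cL$
that vanish on $W_x$ for $d(x,o)<r$, so $\bigcap_r\cL_r=0$. Since $X\cL$ is open,
we can choose $a\geq1$ such that $\cL_a\subset X\cL$ and $K_a$ acts trivially on
$W$. An element $g\in K_{r+2a}$ preserves $\cL$ and acts trivially on $W_x$ for
$d(x,o)<r+a$. As $t^rX=X^{p^r}t^r$, we get
$$(g-1)\cL\subset\cL_{r+a}=\sum_bn(b)t^r\cL_a\subset X^{p^r}\cL.\qedhere$$
\end{proof}

Fix $\nu=c+1$, and write each ball of level $\nu$ as $B=\kappa t^\nu\ZZ_p$ with a
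chosen $\kappa\in K$. For $\xi\in\fg$ let $b(\xi,B)$ be the upper right entry of
$\kappa^{-1}\xi\kappa$. Modulo $p$, and up to a non-zero factor independent of
$\xi$, it is the value of the vector field $\xi$ at the point of $\PP^1(\FF_p)$ to
which $B$ reduces.

\begin{lem}\label{flow}
Let $B$ have level $\nu$, and let $\tau\in\fg$ be such that $b(\tau,B)$ is a unit.
Put $Y_r=\exp(p^r\tau)-1$ and $Y=Y_\nu$.
\begin{itemize}
\item[(a)] $M_B$ is finitely generated over $\FF[[Y]]$.
\item[(b)] For $\xi\in\fg$, $r\geq\nu$ and $\beta=b(\xi,B)/b(\tau,B)$,
$$\bigl(\exp(p^r\xi)-1-\beta Y_r\bigr)M_B\subset Y_r^2M_B.$$
\end{itemize}
\end{lem}

\begin{proof}
Put $h=\kappa t^\nu$ and $q=p^{r-\nu}$, and identify $M_B$ with $\cL$ by means of
$h$. The congruence $\exp(p^r\xi)\equiv1+p^r\xi\pmod{p^{2r}}$ gives
$$h^{-1}\exp(p^r\xi)h\in n\bigl(q\,b(\xi,B)\bigr)K_r.$$
Since $p^{r-c}=pq$, Lemma \ref{deep} shows that
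\begin{equation}\label{approx}
\exp(p^r\xi)\mu\equiv(1+X^q)^{b(\xi,B)}\mu\pmod{X^{pq}\cL},\qquad\mu\in\cL.
\end{equation}
Taking $\xi=\tau$, we find $Y_r\cL+X^{pq}\cL=X^q\cL$. The same identity holds for
$r+1,r+2,\dots$, and $Y_{r+1}=Y_r^p$. By compactness it follows that
$Y_r\cL=X^q\cL$ for all $r\geq\nu$. So $\cL/Y\cL$ is finite, which proves (a).
By (\ref{approx}), $\exp(p^r\xi)-\exp(p^r\beta\tau)$ maps $\cL$ into
$X^{pq}\cL=Y_r^p\cL$. Since $\exp(p^r\beta\tau)=(1+Y_r)^\beta$, this proves (b).
\end{proof}

Call $\tau\in\fg$ {\it elliptic} if its reduction has no eigenvector in $\FF_p^2$.
Then $b(\tau,B)$ is a unit for every $B$.

\begin{cor}\label{graded}
Let $\tau$ be elliptic and let $\fa$ be the augmentation ideal of $\FF[[K_\nu]]$.
There is an $a\geq1$ such that $\fa^aM=Y\fa^{a-1}M+\fa^{a+1}M$.
\end{cor}

\begin{proof}
Let $L$ be the sum of the $M_B$ of level $\nu$. Lemma \ref{flow}(b) with $r=\nu$
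gives $\fa L=YL$. The group $K_\nu$ is uniform, so the graded ring of
$\FF[[K_\nu]]$ is a commutative polynomial ring. The module
$\operatorname{gr}L/Y\operatorname{gr}L$ is generated in degree $0$ and vanishes
in degree $1$, so it is finite. The support of the graded module does not depend
on the choice of a good filtration, and is additive in exact sequences. Since
$M/L$ is finite, $\operatorname{gr}M/Y\operatorname{gr}M$ is finite as well.
\end{proof}

The next proof is a Frobenius descent, of the kind used for ideals in \cite{AWZ}.

\begin{prop}\label{branch}
Let $Z\subset\Sigma$ be an infinite $K$-stable subspace. There is a vector
$v\in\Sigma$ with $n(1)v\neq v$ such that $t^iv\in Z$ for infinitely many
$i\geq0$.
\end{prop}

\begin{proof}
Let $P\subset K$ be the upper triangular subgroup. We treat two situations at
once. In the first, $\Omega=\PP^1(\QQ_p)$, $\Sigma_\Omega=\Sigma$, $H=K$, and
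$\tau$ is elliptic. In the second, $\Omega=\ZZ_p$, $H=P$, and
$\tau=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We claim that
{\it if $Z'\subset\Sigma_\Omega$ is an infinite $H$-stable subspace, then
$Z'\cap\Sigma_{p\ZZ_p}$ is infinite.}

Let $L$ be the sum of the $M_B$ over the balls $B\subset\Omega$ of level $\nu$.
It is open in $\Sigma_\Omega^\vee$ and finitely generated over $\FF[[Y]]$. The
annihilator $S$ of $Z'$ in $L$ is closed, $H$-stable and of infinite index. Hence
$S[1/Y]$ is a proper subspace of the finite-dimensional $\FF((Y))$-space $L[1/Y]$.
For $\xi\in\fg\cap\operatorname{Lie}H$, let $\beta_\xi$ be the endomorphism of
$L[1/Y]$ that acts on $M_B$ by the scalar $b(\xi,B)/b(\tau,B)$ mod $p$. By Lemma
\ref{flow}(b),
$$\beta_\xi\mu=\lim_{r\to\infty}Y_r^{-1}\bigl(\exp(p^r\xi)-1\bigr)\mu,
\qquad\mu\in L.$$
Each $Y_r$ is a power of $Y$, so $\beta_\xi$ preserves $S[1/Y]$. The scalars in
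question are the values of the ratio of vector fields $\xi/\tau$. They depend only
on the ball of level one containing $B$, and as $\xi$ varies they separate the
balls of level one in $\Omega$. Thus $S[1/Y]$ is the direct sum of its components
along these balls.

For some ball $B_1$ of level one the component is a proper subspace. Put
$L'=\bigoplus_{B\not\subset B_1}M_B\subset L$. Then $S+L'$ has infinite index in
$L$. Now $S$ and $L'$ are the intersections of $L$ with the annihilators of $Z'$
and $\Sigma_{B_1}$ in $\Sigma_\Omega^\vee$, so they have finite index in these
annihilators. The sum of the two annihilators therefore has infinite index, and
$Z'\cap\Sigma_{B_1}$ is infinite. An element of $H$ carries $B_1$ to $p\ZZ_p$,
and the claim follows.

For $i\geq1$ put $Z_i=t^{-i}Z\cap\Sigma_{\ZZ_p}$. This space is $P$-stable, because
$t^iPt^{-i}\subset K$. The first case of the claim shows that $Z_1$ is infinite,
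and the second shows inductively that every $Z_i$ is infinite. The operator $X$ is
locally nilpotent on $Z_i$ with finite kernel, so $Z_i$ contains a vector $v_i$
with $X^2v_i=0\neq Xv_i$. The kernel of $X^2$ on $\Sigma_{\ZZ_p}$ is finite, so
one vector occurs as $v_i$ for infinitely many $i$.
\end{proof}

We shall combine this with the following case of the theorems of Ratner \cite{R}
and Margulis--Tomanov \cite{MT}.

\begin{thm}\label{ratner}
(See \cite[\S2]{CV} and \cite{Sh}.) Let $\Gamma_1,\dots,\Gamma_r$ be cocompact
lattices in $SL_2(\QQ_p)$. Suppose that for $i\neq i'$ and $b\in\QQ_p$ the
lattices $\Gamma_i$ and $n(b)\Gamma_{i'}n(b)^{-1}$ are never commensurable. Then
the images of the uniform measures on $p^{-l}\ZZ_p$ under
$b\mapsto(\Gamma_in(b))_i$ converge, as $l\to\infty$, to the invariant probability
measure on $\prod_i\Gamma_i\backslash SL_2(\QQ_p)$.
\end{thm}

Let $D$ be a definite quaternion algebra over $\QQ$, split at $p$, and let
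$\bG=D^\times/\mathbb G_m$, so that $\bG(\QQ_p)\simeq G$. Fix a compact open
subgroup $K^p\subset\bG(\af^p)$ and put
$$\cX=\bG(\QQ)\backslash\bG(\af)/K^p.$$

\begin{prop}\label{global}
Let $\Sigma\subset C^\infty(\cX,\FF)$ be a subrepresentation of finite length.
Let $g_1,\dots,g_r\in\bG(\af)$ have $p$-components in distinct cosets
$\bG(\QQ)g_{i,p}$, and let $c_1,\dots,c_r\in\FF^\times$. Suppose that
$$Z=\Bigl\{v\in\Sigma\ \Big|\ \sum_ic_iv(g_i\kappa)=0
\text{ for all }\kappa\in K\Bigr\}$$
is infinite. Then some $v\in\Sigma$ is not fixed by $SL_2(\QQ_p)$, but is constant
on each of the orbits $g_i\kappa SL_2(\QQ_p)$, $\kappa\in K$.
\end{prop}

\begin{proof}
Take $v$ as in Proposition \ref{branch}. Replacing it by $tv$ if necessary, we may
assume that $t^{2l}v\in Z$ for infinitely many $l>0$. Suppose $K_a$ fixes $v$.
The identity
$$n(b)=\begin{pmatrix}0&1\\-1&b^{-1}\end{pmatrix}
\begin{pmatrix}b^{-1}&0\\0&b\end{pmatrix}
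\begin{pmatrix}1&0\\b^{-1}&1\end{pmatrix}$$
shows that $n(b)v\in Kt^{2l}v$ when $l\geq a$ and $b\in p^{-l}(1+p^a\ZZ_p)$.
For infinitely many $l$, then,
\begin{equation}\label{horo}
\sum_ic_i\,v(g_i\kappa n(b))=0\qquad
\text{for all }\kappa\in K,\ b\in p^{-l}(1+p^a\ZZ_p).
\end{equation}

The stabilizer $\Gamma_i$ of $g_i\kappa$ in $SL_2(\QQ_p)$ is a cocompact
arithmetic lattice. It is commensurable with the conjugate by $g_{i,p}\kappa$ of
one fixed lattice, whose commensurator in $G$ is $\bG(\QQ)$. So the hypothesis of
Theorem \ref{ratner} can fail only if some $\kappa n(b)\kappa^{-1}$ lies in
$g_{i,p}^{-1}\bG(\QQ)g_{i',p}$ with $i\neq i'$. These sets are countable and do not
contain $1$, and a non-trivial unipotent element has a single fixed point on
$\PP^1(\QQ_p)$. Only countably many values of $\kappa\cdot\infty$ are thus
excluded. Every coset of the image of $SL_2(\ZZ_p)$ in $K$ therefore contains a
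$\kappa$ to which Theorem \ref{ratner} applies.

For such a $\kappa$, take a weak limit of the images of the uniform measures on
the sets $p^{-l}(1+p^a\ZZ_p)$ occurring in (\ref{horo}). It is invariant under the
diagonal action of $n(\QQ_p)$, and it is at most $p^a$ times the invariant
measure. The latter is ergodic for $n(\QQ_p)$, so the two measures are equal.
Hence $\sum_ic_iv(g_i\kappa h_i)=0$ for all $h_1,\dots,h_r\in SL_2(\QQ_p)$.
Varying one $h_i$ at a time gives the result.
\end{proof}

\section{Recurrences for weight components}

We keep the notation $D$, $\bG$, $p$, $K^p$ and $\cX$, and fix an isomorphism
$\CC\simeq\overline\QQ_p$. Let $V_m$ be the irreducible algebraic representation
of $\bG_\CC$ of dimension $2m+1$. A {\it form of weight $m$} and level $K_f$ is a
function $\varphi:\bG(\af)/K_f\to V_m$ with $\varphi(\gamma g)=\gamma\varphi(g)$
for $\gamma\in\bG(\QQ)$. The space of these forms is the direct sum of the
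$\pi_f^{K_f}$, over the automorphic representations $\pi$ of $\bG$ with
$\pi_\infty\simeq V_m$. By an {\it eigenform} we mean a non-zero element of one
summand. In this section $K_f=K^pK$. We attach to $\varphi$ the continuous function
$$\varphi_p:\cX\to V_m,\qquad\varphi_p(g)=g_p^{-1}\varphi(g).$$

Let $\cO\subset\overline\QQ_p$ be the ring of integers of a sufficiently large
finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $\FF$.
Put $\cA=C(\cX,\cO)$, and let $\bM$ be the module of $\cO$-valued measures on
$\cX$. It is finitely generated over $\cO[[K]]$. Integration of $\varphi_p$
defines a continuous $K$-equivariant map $\psi_\varphi:\bM\to V_m$.

The Pontryagin dual of $\bM$ is a smooth admissible representation of $G$. It is
therefore locally of finite length \cite[Theorem 2.3.8]{E1}, and since its socle
has finite length it meets only finitely many blocks. Each block is
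anti-equivalent to the category of pseudocompact modules over a certain ring. By
\cite{P} and \cite[\S1]{PT}, the center of this ring is a complete local
noetherian $\cO$-algebra with residue field $\FF$, and the ring is a finite module
over its center. Let $\fz$ be the product of the centers of the blocks that occur,
and $\fm$ its radical. Then $\fz$ acts on $\cA$ and on $\bM$, and commutes with $G$
and with every $\cO$-linear $G$-endomorphism of $\cA$.

\begin{lem}\label{center}\
\begin{itemize}
\item[(a)] The representation $(\cA/\varpi)[\fm]$, whose dual is $\bM/\fm\bM$, has
finite length.
\item[(b)] If $\varphi$ is an eigenform, $\fz$ acts on $\varphi_p$ by a character
$x_\varphi$.
\item[(c)] There is a $\theta\in p^\QQ$, $\theta<1$, such that
$|x_\varphi(z)|\leq\theta$ for all $z\in\fm$ and all eigenforms $\varphi$, of all
weights.
\end{itemize}
\end{lem}

\begin{proof}
The module corresponding to $\bM$ has finite cosocle, so it is finitely generated
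over the rings of the blocks, hence over $\fz$. Its quotient by $\fm$ is finite,
which gives (a). The ring $\fz$ commutes with the Hecke algebra of
$(\bG(\af^p),K^p)$. By strong multiplicity one, the summands $\pi_f^{K_f}$ are
pairwise non-isomorphic simple modules for this algebra. So (b) follows from
Schur's lemma.

Let $\mathfrak n$ be the maximal ideal of $\cO[[K_1]]$. As $\bM/\mathfrak n\bM$ is
finite, $\fm^h\bM\subset\mathfrak n\bM$ for some $h$. Give $V_m$ a norm for which
$\fg$ acts by operators of norm at most $1$. Then $\mathfrak n$ acts by operators
of norm at most $|\varpi|$. The supremum $C$ of the norm on $\psi_\varphi(\bM)$ is
finite and positive, and $|x_\varphi(z)|^hC\leq|\varpi|C$ for $z\in\fm$. This
gives (c).
\end{proof}

Fix an elliptic $\tau\in\fg$. Choose a basis $H,e_+,e_-$ of $\fg\otimes\cO$ with
$H\in\cO\tau$, $[H,e_\pm]=\pm e_\pm$ and $[e_+,e_-]=2H$. For $i\in\ZZ$ let $\pr_i$
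be the projection of $V_m$ on the eigenspace $V_m[i]$ where $H=i$. It is zero if
$|i|>m$. Choose generators $z_1,\dots,z_u$ of the ideal $\fm$. Let $R$ be the
affinoid algebra of the polydisc
$$|z_1|,\dots,|z_u|\leq\theta,\qquad|w|\leq1,$$
and let $A=R\langle j\rangle$. An eigenform $\varphi$ of weight $m$ defines the
point $y_\varphi=(x_\varphi(z_1),\dots,x_\varphi(z_u),m)$ of this polydisc.

\begin{prop}\label{module}
There is a finitely generated $A$-module $\cN$, with $R$-linear operators $e_\pm$
satisfying
\begin{equation}\label{rels}
e_\pm F(j)=F(j\mp1)e_\pm\quad(F\in A),\qquad
e_\mp e_\pm=w(w+1)-j(j\pm1),
\end{equation}
and there is a map of sets $\mu\mapsto\tilde\mu$ from $\bM$ to $\cN$, with the
following property. For every eigenform $\varphi$ of weight $m$ and every
$i\in\ZZ$ there is a map $\lambda_i:\cN\to V_m[i]$, linear with respect to
evaluation at $(y_\varphi,i)$, such that
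$$\lambda_i\circ e_\pm=e_\pm\circ\lambda_{i\mp1},\qquad
\lambda_i(\tilde\mu)=\pr_i\psi_\varphi(\mu).$$
\end{prop}

\begin{proof}
Apply Corollary \ref{graded} to $M=\bM/\fm\bM$, and let $\nu$ and $a$ be the
resulting integers. Extend $\xi_1=\tau$ to a basis $\xi_1,\xi_2,\xi_3$ of $\fg$.
Put $b_i=\exp(p^\nu\xi_i)-1$ and
$b^\alpha=b_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3}$. Let $\mu_1,\dots,\mu_h$
generate $\bM$ over $\Lambda=\cO[[K_\nu]]$. The corollary provides, for each $i$
and each $\alpha$ with $|\alpha|=a$, a relation
\begin{equation}\label{relation}
b^\alpha\mu_i=\sum_{i'}\bigl(b_1P_{\alpha ii'}+Q_{\alpha ii'}\bigr)\mu_{i'}.
\end{equation}
Here $P_{\alpha ii'}$ is an $\cO$-linear combination of monomials of degree $a-1$,
and $Q_{\alpha ii'}$ is the sum of a series in $\Lambda$ of order at least $a+1$
and an element of $z_1\Lambda+\dots+z_u\Lambda$.

Choose $\rho\in p^\QQ$ with $1/p<\rho<1$ and $\theta<\rho^a$. Let $\cD$ be the
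space of series $\sum c_\alpha b^\alpha$ with $c_\alpha\in R$ and
$|c_\alpha|\rho^{|\alpha|}\to0$, normed by $\max|c_\alpha|\rho^{|\alpha|}$. By
\cite[\S4]{ST}, the multiplication of $\Lambda$ makes $\cD$ a Banach $R$-algebra,
and $\|b_ib_{i'}-b_{i'}b_i\|<\rho^2$. Let $\cD_0\subset\cD$ be the commutative
subalgebra of series in $b_1$ alone. Let $\cN_0$ be the left $\cD$-module with
generators $\mu_i$ and relations (\ref{relation}).

We claim that the $b^\beta\mu_i$ with $|\beta|<a$ generate $\cN_0$ over $\cD_0$.
There is a $\sigma<1$ such that $\|Q_{\alpha ii'}\|\leq\sigma\rho^a$, and such that
reordering a monomial of degree $n$ changes it by an element of norm at most
$\sigma\rho^n$. Suppose $\gamma_2+\gamma_3\geq a$. We apply (\ref{relation}) to a
factor of $b^\gamma$ of degree $a$ in $b_2,b_3$. This replaces $b^\gamma\mu_i$ by
an $\cO$-linear combination of terms of the same total degree and of smaller
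degree in $b_2,b_3$, with an error of norm at most $\sigma\rho^{|\gamma|}$.
Repeating this, we write any $x\in\cD^h$ as the sum of three terms: a
$\cD_0$-combination of the proposed generators, a $\cD$-combination of the
relations, both with coefficients of norm $O(\|x\|)$, and an error of norm at most
$\sigma\|x\|$. Iteration on the error converges and proves the claim.

The map $\xi\mapsto p^{-\nu}\log(\exp p^\nu\xi)$, with the logarithm taken in
$\cD$, is a homomorphism of Lie algebras $\fg\to\cD$, compatible with conjugation
by $K_\nu$. Thus the Casimir element $C=H^2+H+e_-e_+$ is central in $\cD$. Write
$\tau=\tau_0H$ and $\zeta=\exp(p^\nu\tau_0)\in1+p\cO$. Then
$$(1+b_1)e_\pm=\zeta^{\pm1}e_\pm(1+b_1),\qquad H=\log(1+b_1)/\log\zeta.$$
Map $\cD_0$ to $A$ by $1+b_1\mapsto\zeta^j$, so that $H\mapsto j$, and define
$$\cN=A\otimes_{\cD_0}\bigl(\cN_0/(C-w(w+1))\cN_0\bigr).$$
The formula $e_\pm(F(j)\otimes x)=F(j\mp1)\otimes e_\pm x$ is well defined, and
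(\ref{rels}) holds. For $\mu\in\bM$ we choose an expression of $\mu$ as a
$\Lambda$-linear combination of the $\mu_i$, and let $\tilde\mu$ be the same
combination in $\cN$.

Finally let $\varphi$ be an eigenform. For the norm used in Lemma \ref{center},
the $b_i$ act on $V_m$ with norm at most $1/p$. So $V_m$ is a $\cD$-module, with
$R$ acting through $y_\varphi$, and $C$ acts by $m(m+1)$. The assignment
$\mu_i\mapsto\psi_\varphi(\mu_i)$ respects (\ref{relation}), and defines a
$\cD$-linear map $\cN_0\to V_m$. Since $1+b_1$ acts on $V_m[i]$ by $\zeta^i$, the
composite of this map with $\pr_i$ induces the required $\lambda_i$.
\end{proof}

For a point $y$ of the polydisc with residue field $k_y$, and a finitely generated
$A$-module $\cN'$, write $\cN'_y=\cN'\otimes_Rk_y$. This is a module over the
principal ideal domain $k_y\langle j\rangle$. The following uniformity is well
known.

\begin{lem}\label{uniform}
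The number of integers at which $\cN'_y$ is not locally free is bounded
independently of $y$.
\end{lem}

\begin{proof}
Consider the minors of a matrix presenting $\cN'$. It suffices to show that, for
$F=\sum F_nj^n\in A$, the number of zeros of $F(y,\cdot)$ is bounded as $y$ runs
over the points where $F(y,\cdot)\neq0$. The ideal generated by the $F_n$ is
closed, and is generated by $F_0,\dots,F_{n_0}$, say. Since $F_n\to0$, the open
mapping theorem gives an $n_1>n_0$ such that each $F_n$ with $n\geq n_1$ is a
combination of these generators with coefficients of norm less than $1$. Then
$|F_n(y)|<\max_{i\leq n_0}|F_i(y)|$ for $n\geq n_1$. By Strassmann's theorem
there are fewer than $n_1$ zeros.
\end{proof}

\begin{prop}\label{sml}
Fix finitely many points $g_a\in\cX$ and functions
$F_a\in\cO\langle j\rangle[1/p]$, and put
$$P_\varphi(i)=\sum_aF_a(i)\,\pr_i\varphi_p(g_a),\qquad i\in\ZZ.$$
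For every $\epsilon>0$ there are integers $l_0,d_0\geq1$ with the following
property. Let $\varphi$ be an eigenform of any weight $m$, and $I\subset[-m,m]$ an
interval of at least $l_0$ integers. Suppose that $P_\varphi$ vanishes on a subset
$J\subset I$ with $|J|\geq\epsilon|I|$. Then $P_\varphi$ vanishes on $j_0+d_0\ZZ$
for some $j_0\in J$.
\end{prop}

\begin{proof}
Put $s=\sum_aF_a\tilde\delta_{g_a}\in\cN$, where $\delta_g$ is the Dirac measure.
Then $P_\varphi(i)=\lambda_i(s)$. Suppose $\cN$ has $r\geq1$ generators. By
Szemer\'edi's theorem \cite{Sz}, there is an $l_1$ such that every subset of
density at least $\epsilon/2$ in an interval of length $l_1$ contains an
arithmetic progression with $r+1$ terms. Put $d_0=l_1!$, and consider the modules
$$\cN^{d,n}=\cN\big/\bigl(As+Ae_-^ds+\dots+Ae_-^{(n-1)d}s\bigr),
\qquad1\leq d\leq l_1,\quad0\leq n\leq r.$$
Write $y=y_\varphi$. By Lemma \ref{uniform}, all the $\cN^{d,n}_y$ are locally free
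at all but $C$ integers, where $C$ does not depend on $\varphi$.

Cut $I$ into blocks of length $l_1$ and a remainder. If
$\epsilon l_0/2>(C+1)l_1$, some block avoids the exceptional integers and meets
$J$ with density at least $\epsilon/2$. We obtain a progression
$j_0,j_0+d,\dots,j_0+rd$ in $J$, with $d\leq l_1$ and $j_0$ not exceptional.

Let $Q$ be the fraction field of $k_y\langle j\rangle$, and let
$U_n\subset\cN_y\otimes Q$ be the span of the $e_-^{id}s$ with $0\leq i<n$. For
some $n\leq r$ we have $U_{n+1}=U_n$, that is, $e_-^dU_n\subset U_n$. By
(\ref{rels}), $e_-^d$ is semilinear for an automorphism of $Q$, and $e_+^de_-^d$
is multiplication by a non-zero element of $Q$. Hence $e_-^dU_n=U_n$, and then
$e_+^dU_n=U_n$. It follows that, for every $i\geq0$, the image of $e_\pm^{id}s$ in
$\cN^{d,n}_y$ is torsion. This image vanishes after localization at $j_0$, where
the module is free.

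Now $\lambda_{j_0}(e_-^{id}s)=e_-^{id}P_\varphi(j_0+id)=0$ for $i<n$, so
$\lambda_{j_0}$ factors through the fiber of $\cN^{d,n}_y$ at $j_0$. We conclude
that
$$e_\pm^{id}P_\varphi(j_0\mp id)=\lambda_{j_0}(e_\pm^{id}s)=0
\qquad\text{for all }i\geq0.$$
Since $|j_0|\leq m$, the maps $e_\pm^{id}:V_m[j_0\mp id]\to V_m[j_0]$ are
injective. So $P_\varphi$ vanishes on $j_0+d\ZZ$, which contains $j_0+d_0\ZZ$.
\end{proof}

\section{Toric periods and central values}

\subsection*{Preliminary notation}

Let $E\subset\CC$ be an imaginary quadratic field, $\eta_E$ its quadratic Hecke
character, and $T=E^\times/\mathbb G_m$. An {\it anticyclotomic character} is a
character $\chi$ of $T(\QQ)\backslash T(\ad)$. Its archimedean component is
$z\mapsto(z/\bar z)^{j(\chi)}$ for an integer $j(\chi)$. Let $U=\prod U_\ell$ be
the maximal compact subgroup of $T(\af)$. Thus $U_\ell=T(\QQ_\ell)$ when $\ell$ is
not split in $E$, and $T(\af)/U$ is torsion free. The group
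$$C_E=T(\QQ)\backslash T(\ad)/U$$
is a compact Lie group. Its identity component is a circle, the image of $T(\RR)$,
and its group of components is $Cl=T(\QQ)\backslash T(\af)/U$.

Let $D$ be a definite quaternion algebra containing $E$, so that $T\subset\bG$.
The character $\eta_E\circ\nrd$ of $\bG(\af)$ is trivial on $\bG(\QQ)$ and on
$T(\af)$. We call its kernel $\bG^+$. A form $\varphi$ of weight $m$ extends to a
function on $\bG(\QQ)\backslash\bG(\ad)$ by
$\varphi(g_fg_\infty)=g_\infty^{-1}\varphi(g_f)$. Let $\pr_j$ now denote the
projection on the subspace of $V_m$ where $T$ acts by $(z/\bar z)^j$. For a
suitable Haar measure, and if $\varphi(gu)=\chi(u)^{-1}\varphi(g)$ for $u\in U$,
the {\it toric period} is
\begin{equation}\label{period}
P(\varphi,\chi)=\int_{T(\QQ)\backslash T(\ad)}\varphi(x)\chi(x)\,dx
=\sum_{a\in Cl}\chi(a)\,\pr_{j(\chi)}\varphi(a).
\end{equation}

\subsection{Non-vanishing of periods}

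We fix $D$, a character $\omega$ of $U$, and a level $K_f=\prod K_\ell$ that is
normalized by $U$ and contained in $\bG^+$. Let $S$ be a finite set of primes,
containing $2$ and $3$, outside which $E$ and $D$ are unramified, $\omega_\ell$ is
trivial, and $U_\ell\subset K_\ell\simeq PGL_2(\ZZ_\ell)$. We consider eigenforms
of level $K_f$ satisfying the following condition.

\begin{hyp}\label{test}
We have $\varphi(gu)=\omega(u)^{-1}\varphi(g)$ for $u\in U$, and $\varphi$ does not
vanish identically on $\bG^+$.
\end{hyp}

\begin{prop}\label{progression}
Let $\chi_2,\chi_3$ be anticyclotomic characters with $\chi_2|_U=\omega$,
$\chi_3|_U=1$ and $j(\chi_3)\neq0$. The eigenforms $\varphi$ that satisfy
Hypothesis \ref{test}, and for which $P(\varphi,\chi_2\chi_3^n)=0$ for all
$n\in\ZZ$, have bounded weight.
\end{prop}

\begin{proof}
Let $\Delta\subset C_E$ be the kernel of $\chi_3$. It is finite, and it maps onto
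$Cl$ because $\chi_3$ maps the identity component onto the unit circle. Poisson
summation, applied to the smooth function $\varphi\chi_2$ on $C_E$, gives
\begin{equation}\label{finite}
\sum_{\delta\in\Delta}\chi_2(\delta)\,\delta_\infty^{-1}\varphi(\delta_f)=0.
\end{equation}
Here each $\delta$ has been lifted to $(\delta_f,\delta_\infty)\in T(\ad)$. With
$n=|\Delta|$ we have $\delta^n\in T(\QQ)U$. So $\chi_2(\delta)$ is a root of
unity, and $\delta_\infty^n\in T(\QQ)$. In particular $\delta_\infty$ is an
algebraic point of $T$.

The $\delta_\infty$ are distinct modulo $T(\QQ)$. Indeed, if
$\delta_\infty/\delta'_\infty\in T(\QQ)$, then $\delta/\delta'$ is represented by
an element $a\in T(\af)$. Its $n$th power lies in $T(\QQ)U$ and has trivial
archimedean component, so $a^n\in U$. Hence $a\in U$, and $\delta=\delta'$ in $C_E$.

Choose a prime $q\notin S$ that splits completely in a number field containing $E$
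over which all the $\delta_\infty$ are defined, and fix $\CC\simeq\overline\QQ_q$.
If $q$ is large, the $\delta_\infty$ become elements of $U_q$, and the
$q$-components of the $\delta_f$ lie in $U_q$. Changing the lifts, we make the
latter trivial. We now use \S\S1--2 with $q$ in place of $p$, and with $\cO$
containing the values of $\omega$ and the $\chi_2(\delta)$. Let
$g_\delta\in T(\af)$ be equal to $\delta_f$ away from $q$ and to $\delta_\infty$
at $q$. Since $\varphi_q(g\kappa)=\kappa^{-1}\varphi_q(g)$, relation
(\ref{finite}) becomes
\begin{equation}\label{qadic}
\sum_\delta\chi_2(\delta)\,\varphi_q(g_\delta\kappa)=0
\qquad\text{for all }\kappa\in K.
\end{equation}
The $q$-components of the $g_\delta$ lie in distinct cosets of $\bG(\QQ)$.

Let $\cX^+\subset\cX$ be the image of $\bG^+$. It is open and closed, and it is
stable under $U$ and, because $q$ splits in $E$, under $\bG(\QQ_q)$. Let $\Sigma$
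consist of the functions in $(\cA/\varpi)[\fm]$ that are supported on $\cX^+$ and
transform by $\omega^{-1}$ under $U^q=\prod_{\ell\neq q}U_\ell$. It has finite
length by Lemma \ref{center}(a). Let $Z\subset\Sigma$ be the subspace defined in
Proposition \ref{global} by the points $g_\delta$ and the reductions of the
$\chi_2(\delta)$. None of these objects depends on $\varphi$.

Multiply the coordinates of $\varphi_q$ by the characteristic function of $\cX^+$.
By Hypothesis \ref{test} and the irreducibility of $V_m$ under $K$, the resulting
functions span a space of dimension $2m+1$. Multiplication by this characteristic
function is a $\bG(\QQ_q)$-endomorphism of $\cA$, so $\fz$ acts on this space by
$x_\varphi$. The reduction of its unit ball is therefore a subspace of
$\Sigma\otimes\overline\FF$ of dimension $2m+1$, and by (\ref{qadic}) it lies in
$Z\otimes\overline\FF$.

If the weights were unbounded, $Z$ would be infinite. Proposition \ref{global}
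would then give a $v\in\Sigma$, not fixed by $SL_2(\QQ_q)$, that is constant on
each orbit $g_\delta\kappa SL_2(\QQ_q)$. It would also be constant on the
translates of these orbits by $U^q$. As $\Delta$ maps onto $Cl$ and
$U_q\subset K$, this accounts for every orbit that meets $T(\af)$. But by strong
approximation the orbits of $SL_2(\QQ_q)$ on $\cX$ are the fibers of
$$\nrd:\cX\to\QQ_{>0}^\times\backslash\af^\times/(\af^\times)^2\nrd(K^q),$$
and the kernel of $\eta_E$ on $\af^\times$ is generated by $\QQ_{>0}^\times$ and
the norms from $E$. So every orbit in $\cX^+$ meets $T(\af)$. Since $v$ vanishes
outside $\cX^+$, it is fixed by $SL_2(\QQ_q)$, a contradiction.
\end{proof}

\begin{thm}\label{periods}
For every $\epsilon>0$ there is an $l$ with the following property. Let $\varphi$
be an eigenform of level $K_f$ and weight $m$ satisfying Hypothesis \ref{test},
and let $I\subset[-m,m]$ be an interval of at least $l$ integers. Then
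$P(\varphi,\chi)=0$ for at most $\epsilon|I|$ of the characters $\chi$ with
$\chi|_U=\omega$ and $j(\chi)\in I$.
\end{thm}

\begin{proof}
Let $h=|Cl|$. Choose a prime $p\notin S$, inert in $E$ and prime to $h$, and
representatives $a$ of $Cl$ with $a_p=1$. The Lie algebra of $T(\QQ_p)\subset K$
is spanned by an elliptic element $\tau$. With the right sign for $H$, the
projections $\pr_j$ of \S2 are those of (\ref{period}).

Let $\chi_1$ be a character of $C_E$ with $e=j(\chi_1)>0$. For each $a$ write
$a^h\in\alpha_aU$ with $\alpha_a\in E^\times$. Then
$\chi_1(a)^h=(\alpha_a/\bar\alpha_a)^{-e}$, and $\alpha_a/\bar\alpha_a$ is a unit
in the unramified field $E_p$. Replacing $\chi_1$ by a power, we may assume that
$\chi_1(a)\equiv1\pmod p$ for every $a$. Then
$$\chi_1(a)^n=\exp\bigl(-en\,h^{-1}\log(\alpha_a/\bar\alpha_a)\bigr),
\qquad n\in\ZZ.$$

The characters that restrict to $\omega$ fall into finitely many cosets
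$\chi_0\chi_1^\ZZ$, and it is enough to treat one of them. Put
$$F_a(j)=\chi_0(a)\exp\bigl(-(j-j(\chi_0))\,h^{-1}
\log(\alpha_a/\bar\alpha_a)\bigr).$$
The logarithm is divisible by $p$, so $F_a\in\cO\langle j\rangle[1/p]$ for a
suitable $\cO$. With $g_a=a$, formula (\ref{period}) says that
$P(\varphi,\chi)=P_\varphi(j(\chi))$ for $\chi\in\chi_0\chi_1^\ZZ$. Note that
$j(\chi)$ determines $\chi$ within the coset.

Let $l_0$ and $d_0$ be given by Proposition \ref{sml}. Suppose that $|I|\geq l_0$,
and that more than $\epsilon|I|$ characters of the coset have $j(\chi)\in I$ and
vanishing period. Then $P(\varphi,\chi_2\chi_1^{d_0n})=0$ for all $n\in\ZZ$, where
$\chi_2$ is one of the finitely many characters $\chi_0\chi_1^i$, $0\leq i<d_0$.
Proposition \ref{progression} bounds $m$ by some $m_0$ independent of $\varphi$
and $I$. Since $|I|\leq2m+1$, we may take $l=\max(l_0,2m_0+2)$.
\end{proof}

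\subsection{Non-vanishing of central values}

Let $f$ be a newform of weight $k=2m+2$ and trivial character, and $\pi$ the
corresponding representation of $PGL_2(\ad)$. For $\chi$ anticyclotomic, let
$L(s,f,\chi)$ be the $L$-function of $\pi_E\otimes\chi$, with center $s=\frac12$.
Its root number $\varepsilon(f,\chi)=\prod_v\varepsilon_v(f,\chi)$ is $\pm1$.
Consider the set of places $v$ at which $\varepsilon_v(f,\chi)\neq\eta_{E,v}(-1)$.
Its finite members are non-split in $E$ and divide the level of $f$, and it
contains $\infty$ exactly when $|j(\chi)|\leq m$. For $|j(\chi)|\leq m$ this set,
and hence the root number, depends on $\chi$ only through $\chi|_U$.

\begin{thm}\label{wald}
(Tunnell \cite{T}, Saito \cite{Sa}, Waldspurger \cite{W}.) Suppose
$|j(\chi)|\leq m$ and $\varepsilon(f,\chi)=1$. The set above is the ramification
set of a definite quaternion algebra $D\supset E$, and $\pi$ has a
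Jacquet--Langlands transfer $\pi^D$, with $\pi^D_\infty\simeq V_m$. We have
$\operatorname{Hom}_{T(\QQ_v)}(\pi^D_v\otimes\chi_v,\CC)\neq0$ for all $v$. The
integral against $\chi$ over $T(\QQ)\backslash T(\ad)$ is non-zero on $\pi^D$ if
and only if $L(\frac12,f,\chi)\neq0$.
\end{thm}

Let $\fX_N$ be the set of anticyclotomic characters of conductor dividing $N$.

\begin{thm}\label{mainthm}
For every $E$, $N$ and $\epsilon>0$ there is an $l$ with the following property.
Let $f$ be a newform of level dividing $N$, trivial character and weight $k$,
without complex multiplication by $E$. Let $I\subset(-k/2,k/2)$ be an interval of
at least $l$ integers. Then
$$\#\bigl\{\chi\in\fX_N\ \big|\ j(\chi)\in I,\ \varepsilon(f,\chi)=1,\
L(\tfrac12,f,\chi)=0\bigr\}\leq\epsilon|I|.$$
\end{thm}

\begin{proof}
Only finitely many pairs $(D,\omega)$, with $\omega=\chi|_U$, arise from Theorem
\ref{wald} as $f$ and $\chi$ vary. We may therefore fix one of them, together with
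an embedding $E\subset D$. By Theorems \ref{periods} and \ref{wald}, it suffices
to find in each $\pi^D$ an eigenform that satisfies Hypothesis \ref{test} and
whose level does not depend on $f$.

Outside a fixed finite set of primes we take spherical vectors. At each remaining
prime $\ell$, choose a compact open subgroup $C_\ell\supset U_\ell$. The
representation $\pi^D_\ell$ contains a non-zero vector on which $U_\ell$ acts by
$\omega_\ell^{-1}$. This follows from Theorem \ref{wald} if $\ell$ is non-split,
and from the Kirillov model if $\ell$ is split. Moreover the restrictions
$\pi^D_\ell|_{C_\ell}$ belong to finitely many isomorphism classes. Indeed there
are finitely many discrete series representations of $PGL_2(\QQ_\ell)$ of bounded
conductor, and the restriction of a principal series representation to a compact
subgroup depends only on the restriction of the inducing character to
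$\ZZ_\ell^\times$. The vector can thus be chosen fixed by an open normal subgroup
$K_\ell\subset C_\ell$ independent of $f$, and we may assume $K_\ell\subset\bG^+$.

The tensor product of these vectors is an eigenform $\varphi$ of fixed level, on
which $U$ acts by $\omega^{-1}$. If $\varphi$ vanished on $\bG^+$, we would have
$(\eta_E\circ\nrd)\varphi=-\varphi$. Then $\pi\simeq\pi\otimes\eta_E$, which means
that $f$ has complex multiplication by $E$.
\end{proof}

\begin{rmk}\label{count}
Let $\chi_1$ be a character of $C_E$ with $e=j(\chi_1)>0$. Within the range
$|j|<k/2$, multiplication by $\chi_1$ preserves both $\fX_N$ and the root number.
So if one character in this range has root number $+1$, at least $|I|/e-1$
characters with $j(\chi)\in I$ do. The theorem therefore says that the proportion
of non-vanishing tends to $1$. The number of newforms of level dividing $N$ and
weight $k$ with complex multiplication by $E$ is bounded. Summing over all $f$ of
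weight $k$, we see that only $o(k^2)$ pairs $(f,\chi)$ in this range have root
number $+1$ and vanishing central value.
\end{rmk}

\begin{rmk}
If $f$ has complex multiplication by $E$, then $L(s,f,\chi)$ is a product of two
Hecke $L$-functions, each with its own root number. When both are $-1$ the central
value vanishes although $\varepsilon(f,\chi)=1$. This is why such forms are
excluded.
\end{rmk}

\section{Bounded twists and spherical harmonics}

Because the length in Theorem \ref{mainthm} is independent of the weight, we can
keep the interval fixed and let the forms vary. Because the exceptional proportion
is arbitrarily small, we can treat several forms together.

\begin{cor}\label{bounded}
For every $E$, $N$ and $r$ there is an $l$ with the following property. Let
$f_1,\dots,f_r$ be newforms as in Theorem \ref{mainthm}, of weights $k_i\geq2l$.
Suppose that some $\chi_0\in\fX_N$ satisfies $|j(\chi_0)|<k_i/2$ and
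$\varepsilon(f_i,\chi_0)=1$ for all $i$. Then there is a $\chi\in\fX_N$ with
$0\leq j(\chi)<l$ such that
$$L(\tfrac12,f_1,\chi)\cdots L(\tfrac12,f_r,\chi)\neq0.$$
\end{cor}

\begin{proof}
With $\chi_1$ and $e$ as in Remark \ref{count}, apply Theorem \ref{mainthm} with
$\epsilon=1/(2re)$. Enlarge $l$ so that $l>2e$, and take $I=\{0,\dots,l-1\}$.
At least $l/e-1$ of the characters $\chi_0\chi_1^n$ have $j\in I$, and they have
root number $+1$ for every $f_i$. At most $l/(2e)$ of them make one of the factors
vanish.
\end{proof}

The simplest case of Theorem \ref{periods} can be stated without $L$-functions.
Let $D$ be the algebra of rational Hamilton quaternions, acting by conjugation on
the unit sphere $S^2$ of pure quaternions. A {\it Hecke eigenfunction} of degree
$m$ is a non-zero spherical harmonic of degree $m$ that is invariant under the
units of the Hurwitz order and is an eigenvector of the Hecke operators at all odd
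primes. Let $Y_m^j$, $|j|\leq m$, be the standard spherical harmonics for the axis
through $i$. The quarter turn about this axis acts on a Hecke eigenfunction by a
sign, so only the $Y_m^j$ with $j$ in one even residue class modulo $4$ can occur
in it.

\begin{cor}
Let $\sum_ja_jY_m^j$ be a Hecke eigenfunction of degree $m$. Then $a_j\neq0$ for
all but $o(m)$ of the $j\in[-m,m]$ in this residue class, uniformly in the
eigenfunction.
\end{cor}

\begin{proof}
Realize $V_m$ as the space of spherical harmonics of degree $m$. The Hurwitz order
has class number one, so the given function is $\varphi(1)$ for an eigenform
$\varphi$ whose level is the image of the unit group of the completed Hurwitz
order. The component at $2$ of its automorphic representation is an unramified
character of order at most $2$. Take $E=\QQ(i)$, and shrink the level at $2$ so
that it lies in $\bG^+$. Then $\varphi$ satisfies Hypothesis \ref{test} for one of
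two characters $\omega$. The group $Cl$ is trivial and $T(\QQ)\cap U$ is generated
by $1+i$, which has order $4$. So the characters with $\chi|_U=\omega$ correspond
bijectively to the integers $j$ in the given class, and by (\ref{period}) their
periods are the weight components of $\varphi(1)$. Apply Theorem \ref{periods}.
\end{proof}

\begin{thebibliography}{AWZ}

\bibitem[AWZ]{AWZ} K. Ardakov, F. Wei and J. J. Zhang, Reflexive ideals in Iwasawa
algebras, {\it Adv. Math.}, {\bf 218} (2008), 865--901.

\bibitem[BGT]{BGT} J. Bell, D. Ghioca and T. Tucker, The dynamical Mordell--Lang
problem, arXiv:1401.6659.

\bibitem[Be]{Be} J.-P. B\'ezivin, Une g\'en\'eralisation du th\'eor\`eme de
Skolem--Mahler--Lech, {\it Quart. J. Math. Oxford}, {\bf 40} (1989), 133--138.

\bibitem[BT]{BT} A. Burungale and Y. Tian, Horizontal non-vanishing of Heegner
points and toric periods, arXiv:1712.01465.

\bibitem[CH]{CH} M. Chida and M.-L. Hsieh, Special values of anticyclotomic
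$L$-functions for modular forms, {\it J. reine angew. Math.}, {\bf 741} (2018),
87--131.

\bibitem[Co]{Co} P. Colmez, Repr\'esentations de $GL_2(\QQ_p)$ et
$(\varphi,\Gamma)$-modules, {\it Ast\'erisque}, {\bf 330} (2010), 281--509.

\bibitem[Cor]{Cor} C. Cornut, Mazur's conjecture on higher Heegner points,
{\it Invent. Math.}, {\bf 148} (2002), 495--523.

\bibitem[CV]{CV} C. Cornut and V. Vatsal, CM points and quaternion algebras,
{\it Doc. Math.}, {\bf 10} (2005), 263--309.

\bibitem[E1]{E1} M. Emerton, Ordinary parts of admissible representations of
$p$-adic reductive groups I, {\it Ast\'erisque}, {\bf 331} (2010), 355--402.

\bibitem[E2]{E2} M. Emerton, On a class of coherent rings, with applications to
the smooth representation theory of $GL_2(\QQ_p)$ in characteristic $p$, preprint
(2008).

\bibitem[F]{F} W. Fu, Sharp bounds on multiplicities of Bianchi modular forms,
{\it Ann. of Math.}, {\bf 200} (2024), 123--152.

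\bibitem[G]{G} R. Greenberg, On the Birch and Swinnerton-Dyer conjecture,
{\it Invent. Math.}, {\bf 72} (1983), 241--265.

\bibitem[H]{H} M.-L. Hsieh, Special values of anticyclotomic Rankin--Selberg
$L$-functions, {\it Doc. Math.}, {\bf 19} (2014), 709--767.

\bibitem[MT]{MT} G. Margulis and G. Tomanov, Invariant measures for actions of
unipotent groups over local fields on homogeneous spaces, {\it Invent. Math.},
{\bf 116} (1994), 347--392.

\bibitem[Ma]{Ma} S. Marshall, Bounds for the multiplicities of cohomological
automorphic forms on $GL_2$, {\it Ann. of Math.}, {\bf 175} (2012), 1629--1651.

\bibitem[Mz]{Mz} B. Mazur, Modular curves and arithmetic, in {\it Proceedings of
the International Congress of Mathematicians} (Warsaw, 1983), 185--211.

\bibitem[Me]{Me} C. Methfessel, On the zeros of recurrence sequences with
non-constant coefficients, {\it Arch. Math.}, {\bf 74} (2000), 201--206.

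\bibitem[MV]{MV} P. Michel and A. Venkatesh, Heegner points and non-vanishing of
Rankin/Selberg $L$-functions, {\it Clay Math. Proc.}, {\bf 7} (2007), 169--183.

\bibitem[P]{P} V. Pa\v sk\=unas, The image of Colmez's Montreal functor,
{\it Publ. Math. IH\'ES}, {\bf 118} (2013), 1--191.

\bibitem[PT]{PT} V. Pa\v sk\=unas and S.-N. Tung, Finiteness properties of the
category of mod $p$ representations of $GL_2(\QQ_p)$, {\it Forum Math. Sigma},
{\bf 9} (2021), e80.

\bibitem[R]{R} M. Ratner, Raghunathan's conjectures for Cartesian products of real
and $p$-adic Lie groups, {\it Duke Math. J.}, {\bf 77} (1995), 275--382.

\bibitem[Sa]{Sa} H. Saito, On Tunnell's formula for characters of $GL(2)$,
{\it Compositio Math.}, {\bf 85} (1993), 99--108.

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, Algebras of $p$-adic
distributions and admissible representations, {\it Invent. Math.}, {\bf 153}
(2003), 145--196.

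\bibitem[Sh]{Sh} N. Shah, Unipotent flows on products of $SL(2,K)/\Gamma$'s,
{\it S\'eminaires et Congr\`es}, {\bf 20} (2009), 71--106.

\bibitem[Sz]{Sz} E. Szemer\'edi, On sets of integers containing no $k$ elements in
arithmetic progression, {\it Acta Arith.}, {\bf 27} (1975), 199--245.

\bibitem[T]{T} J. Tunnell, Local $\varepsilon$-factors and characters of $GL(2)$,
{\it Amer. J. Math.}, {\bf 105} (1983), 1277--1307.

\bibitem[V]{V} V. Vatsal, Uniform distribution of Heegner points,
{\it Invent. Math.}, {\bf 148} (2002), 1--46.

\bibitem[W]{W} J.-L. Waldspurger, Sur les valeurs de certaines fonctions $L$
automorphes en leur centre de sym\'etrie, {\it Compositio Math.}, {\bf 54} (1985),
173--242.

\end{thebibliography}
\end{document}
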